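\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{cite}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\usepackage[textwidth=16.0cm,textheight=21.0cm,centering]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[The linearized $2$-Hessian equation]
{$C^{1/2}$ regularity and the Harnack inequality for the linearized $2$-Hessian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the analogue of the Caffarelli-Guti\'errez theorem for the $2$-Hessian equation in every dimension.
If $u$ is a bounded smooth $2$-admissible function whose density $\sigma_2[D^2u]$ lies between two positive constants, then solutions of the equation linearized at $u$ satisfy an interior Harnack inequality and interior $C^{1/2}$ and $W^{1,2}$ estimates.
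Neither convexity of $u$ nor a modulus of continuity of the density is used, and the H\"older exponent does not depend on the dimension or on the density bounds.
The upper density bound enters only through Lyu's recent $C^{1,\gamma}$ estimate for $u$.
On strictly mean convex domains we obtain a global $C^{1/2}$ estimate that requires only the lower density bound.
Applications include Lipschitz stability for the $2$-Hessian equation and interior estimates for fourth order equations of affine maximal type.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns interior H\"older estimates and the Harnack inequality for the linearized $2$-Hessian equation
\begin{equation}\label{eqn1.1}
L_uv:=\sigma_2^{ij}\big[D^2u\big]v_{ij}=g\quad\text{in }B_2\subset\mathbb R^n,
\end{equation}
together with global estimates for the Dirichlet problem
\begin{equation}\label{eqn1.2}
\begin{cases}
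L_uv=g&\text{in }\Omega,\\
v=\varphi&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Here $n\geq2$, $\Omega$ is a smooth bounded domain, and repeated indices are summed.
For a real symmetric matrix $H$,
\[
\sigma_2[H]:=\frac12\left((\tr H)^2-|H|^2\right),\quad
\sigma_2^{ij}[H]:=(\tr H)\delta_{ij}-H_{ij}.
\]
We write $H\in\Gamma_2$ if $\tr H>0$ and $\sigma_2[H]>0$.
The potential $u$ is $2$-admissible if $D^2u\in\Gamma_2$ everywhere, and its density is
\[
f:=\sigma_2\big[D^2u\big].
\]
The cone $\Gamma_2$ is convex, and on it $\sigma_2^{1/2}$ is concave and $(\sigma_2^{ij})$ is positive definite \cite{CNS}.
Since $\partial_i\sigma_2^{ij}[D^2u]=0$, the operator $L_u$ is also in divergence form.
Its ellipticity ratio can be of order $(\Delta u)^2/f$, so it is not controlled by the density.

For $n=2$, \eqref{eqn1.1} is the linearized Monge-Amp\`ere equation.
Caffarelli-Guti\'errez \cite{CG} proved the Harnack inequality and H\"older estimates for the linearized Monge-Amp\`ere equation in all dimensions, when the density of the convex potential lies between two positive constants.
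Their theorem is a basic tool for fourth order equations, notably in Trudinger-Wang's solution of the affine Bernstein problem \cite{TW}.
Le \cite{Le} established a global H\"older estimate, and in the plane Wang-Zhou \cite{WZ} recently obtained interior gradient H\"older estimates.

The proof in \cite{CG} rests on affine invariance and on the geometry of sections, and both are lost for $\sigma_2$ when $n\geq3$.
Mooney \cite[Section~4]{Mooney} discusses this obstacle to a Caffarelli-Guti\'errez theory for Hessian equations.
For $f=1$ he proves a measure estimate for supersolutions of $L_u$, assuming a $W^{2,q}$ bound on $u$ with $q>2$.
Li-Wu \cite{LiWu} constructed barriers for $L_u$, also for constant density, in their proof of the interior Hessian estimate.
That estimate was extended to H\"older densities by Chen-Zhou-Zhu \cite{CZZ} and to Dini densities by Hung-Liu-Trudinger \cite{HLT}.
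In these cases $L_u$ is uniformly elliptic, with constants depending on the modulus of continuity of $f$.
When $f$ is only bounded between positive constants, Lyu \cite{Lyu} proved that $u$ is bounded in $C^{1,\gamma}$ and in $W^{2,1+\varepsilon}$ for small $\gamma,\varepsilon>0$; see also He \cite{He}.

The general linear theories do not cover this last situation.
The Harnack inequalities of Trudinger \cite{Trudinger} and Bella-Sch\"affner \cite{BS} for nonuniformly elliptic equations would require $\Delta u\in L^q$ with $q>n-1$, and they give no H\"older estimate.
The theory of Cordes \cite{Cordes} and Talenti \cite{Talenti} requires the coefficient matrix $a$ to satisfy $(\tr a)^2\geq(n-1+\epsilon)|a|^2$ for a fixed $\epsilon>0$.
The coefficients of $L_u$ satisfy
\[
(\tr a)^2-(n-1)|a|^2=2(n-1)f,
\]
so the Cordes margin tends to zero where $\Delta u$ is large.
To our knowledge, the analogue of the theorem of \cite{CG} for \eqref{eqn1.1} has remained open for every $n\geq3$.
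We prove it in Corollary~\ref{cor1.4}.

Throughout the paper, $\lambda>0$ is a constant, and
\begin{equation}\label{eqn1.3}
\max\left\{2,\frac n2\right\}<p\leq\infty,\quad p\neq\frac{2n}3,\quad
\alpha:=\min\left\{\frac12,\,2-\frac np\right\}.
\end{equation}
In particular, $\alpha=1/2$ when $p=\infty$.
Our first theorem turns any gradient H\"older bound for the potential into a H\"older estimate for $v$ with the fixed exponent $\alpha$.

\begin{theorem}\label{thm1.1}
Let $u\in C^4(B_2)$ be $2$-admissible, with $f\geq\lambda$ and $\|u\|_{C^{1,\gamma}(B_2)}\leq A$ for some $0<\gamma<1$.
Then every bounded solution $v\in C^3(B_2)$ of \eqref{eqn1.1} satisfies
\begin{equation}\label{eqn1.4}
\|v\|_{C^{\alpha}(B_{1/2})}+\|Dv\|_{L^2(B_{1/2})}
\leq C\left(\|v\|_{L^\infty(B_2)}+\|g\|_{L^p(B_2)}\right),
\end{equation}
where $C$ depends only on $n$, $p$, $\lambda$, $\gamma$, and $A$.
\end{theorem}

For the Harnack inequality, a Lipschitz bound on the potential is enough.

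\begin{theorem}\label{thm1.2}
Let $u\in C^4(B_2)$ be $2$-admissible, with $f\geq\lambda$ and $|Du|\leq A$ in $B_2$.
Then every nonnegative solution $v\in C^3(B_2)$ of \eqref{eqn1.1} satisfies
\begin{equation}\label{eqn1.5}
\sup_{B_{1/2}}v\leq C\left(\inf_{B_{1/2}}v+\|g\|_{L^p(B_2)}\right),
\end{equation}
where $C$ depends only on $n$, $p$, $\lambda$, and $A$.
\end{theorem}

Let $\mathcal H$ be the sum of the principal curvatures of $\partial\Omega$, taken positive on spheres.
We call $\Omega$ strictly mean convex if $\mathcal H>0$.
On such domains the Dirichlet problem admits an estimate in which no norm of $u$ appears.

\begin{theorem}\label{thm1.3}
Let $\Omega$ be strictly mean convex, and let $u\in C^2(\overline\Omega)$ be $2$-admissible with $f\geq\lambda$.
Then every solution $v\in C^2(\overline\Omega)$ of \eqref{eqn1.2} satisfies
\begin{equation}\label{eqn1.6}
\|v\|_{C^\alpha(\overline\Omega)}+\|Dv\|_{L^2(\Omega)}
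\leq C\left(\|\varphi\|_{C^2(\partial\Omega)}+\|g\|_{L^p(\Omega)}\right),
\end{equation}
where $C$ depends only on $n$, $p$, $\lambda$, and $\Omega$.
\end{theorem}

The proof of Theorem~\ref{thm1.1} adapts the main idea of Lyu \cite[Section~3]{Lyu}.
He compares $u$ with an average of its translates at scale $h$.
If the Hessian of the average has size $M$, then ellipticity in the $n-1$ transverse directions makes a large second difference persist over a distance of order $Mh$, and an integral bound rules this out.
We use both parts of this argument in integral form.
An identity for the Laplacian transverse to $Dv$ shows that a concentration of $|Dv|^2$ persists in $n-1$ directions.
Hence a $W^{1,2}$ bound yields a $C^{1/2}$ bound in any dimension.
This step and Theorem~\ref{thm1.3} are a borderline version of Cordes's method of radial weights \cite{Cordes}.
The main difficulty is the interior $W^{1,2}$ bound, since the energy of $L_u$ controls only $|Dv|^2/\Delta u$.
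We obtain it by testing the same identity with a function of $u_h-u$, where $u_h$ is a mollification of $u$.
The resulting error can be absorbed once the transverse distance $Mh$ is small, and this is what the $C^{1,\gamma}$ bound provides.
Theorem~\ref{thm1.2} follows the scheme of Moser \cite{Moser} and Bombieri-Giusti \cite{BG}, using a new Sobolev inequality for the measure $\Delta u\,dx$.

The remaining results assume
\begin{equation}\label{eqn1.7}
0<\lambda\leq f\leq\Lambda.
\end{equation}
Together with Lyu's estimate, Theorems~\ref{thm1.1} and~\ref{thm1.2} give the Caffarelli-Guti\'errez theorem for $\sigma_2$.

\begin{corollary}\label{cor1.4}
Let $u\in C^4(B_2)$ be bounded and $2$-admissible, with \eqref{eqn1.7} in $B_2$, and let $v\in C^3(B_2)$ solve \eqref{eqn1.1}.
Then \eqref{eqn1.4} holds if $v$ is bounded, and \eqref{eqn1.5} holds if $v\geq0$.
The constant $C$ depends only on $n$, $p$, $\lambda$, $\Lambda$, and $\|u\|_{L^\infty(B_2)}$.
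\end{corollary}

The difference of two solutions of the nonlinear equation solves the equation linearized at their midpoint.
The midpoint has no upper density bound, but Theorems~\ref{thm1.1} and~\ref{thm1.2} still apply.

\begin{corollary}\label{cor1.5}
Let $u_1,u_2\in C^4(B_2)$ be bounded and $2$-admissible, with densities $f_1,f_2$ satisfying \eqref{eqn1.7}.
Then $v:=u_1-u_2$ satisfies \eqref{eqn1.4} with $g:=f_1-f_2$, and it satisfies \eqref{eqn1.5} if $u_1\geq u_2$.
The constant $C$ depends only on $n$, $p$, $\lambda$, $\Lambda$, and the $L^\infty$ norms of $u_1$ and $u_2$.
\end{corollary}

For $0\leq\theta<1$, the Euler-Lagrange equation of $\int f^\theta$, or of $\int\log f$ when $\theta=0$, is
\begin{equation}\label{eqn1.8}
L_u\big(f^{\theta-1}\big)=0.
\end{equation}
In the plane, $\theta=1/4$ gives the affine maximal surface equation and $\theta=0$ gives Abreu's equation.
As in \cite{TW}, the linear theory reduces the regularity of \eqref{eqn1.8} to density bounds.

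\begin{corollary}\label{cor1.6}
Let $u\in C^\infty(B_2)$ be a bounded $2$-admissible solution of \eqref{eqn1.8} satisfying \eqref{eqn1.7}.
Then for every $m\in\mathbb N$, the norm $\|u\|_{C^m(B_{1/2})}$ is bounded in terms of $n$, $m$, $\theta$, $\lambda$, $\Lambda$, and $\|u\|_{L^\infty(B_2)}$.
If $u$ is a smooth $2$-admissible solution of \eqref{eqn1.8} in $\mathbb R^n$ with \eqref{eqn1.7} and $|u|\leq C(1+|x|^2)$, then $u$ is a quadratic polynomial.
\end{corollary}

The lower density bound cannot be omitted from the interior estimates.
For $u=\frac12\big(x_1^2+\delta\sum_{i\geq2}x_i^2\big)$ and $\kappa^2=\frac{1+(n-2)\delta}{(n-1)\delta}$, the functions $\cos(\kappa x_1)\cosh x_2$ and $e^{\kappa x_1/2}\cos(x_2/2)$ solve $L_uv=0$.
They violate \eqref{eqn1.4} and \eqref{eqn1.5}, respectively, as $\delta\to0$.
Dividing $u$ by $\sqrt f$ shows that the constants must also depend on the size of $u$.
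For $p<2n/3$, the exponent $2-n/p$ is optimal already for the Laplacian.
We do not know whether the exponent $1/2$ can be raised when $n\geq3$, and our proofs do not extend to the linearized $k$-Hessian equation with $k\geq3$.

Section~\ref{sec2} develops the transverse identity and proves Theorem~\ref{thm1.3}.
Theorem~\ref{thm1.1} is proved in Section~\ref{sec3}, and Theorem~\ref{thm1.2} and the corollaries in Section~\ref{sec4}.
The Sobolev inequality is proved in the appendix.

\section{Global H\"older estimates}\label{sec2}

In each proof, $c,C>0$ denote constants that depend only on the quantities named in the statement being proved.
For a $2$-admissible potential $u$, set
\[
|\xi|_u^2:=\sigma_2^{ij}\big[D^2u\big]\xi_i\xi_j,\quad d\mu:=\Delta u\,dx.
\]

\subsection{The transverse identity}

We begin with two pointwise inequalities.
The second is G{\aa}rding's inequality for $\sigma_2$.

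\begin{lemma}\label{lem2.1}
Let $H\in\Gamma_2$.
For every $\xi\in\mathbb R^n$ and every symmetric matrix $V$,
\begin{gather}
\sigma_2[H]|\xi|^2+\frac12\left(|H|^2|\xi|^2-|H\xi|^2\right)
\leq(\tr H)\,\sigma_2^{ij}[H]\xi_i\xi_j\leq2(\tr H)^2|\xi|^2,\label{eqn2.1}\\
4\sigma_2[H]\,\sigma_2[V]\leq\left(\sigma_2^{ij}[H]V_{ij}\right)^2.\label{eqn2.2}
\end{gather}
\end{lemma}

\begin{proof}
Let $|\xi|=1$, $S:=\tr H$, and $b:=H\xi\cdot\xi$, so that $\sigma_2^{ij}[H]\xi_i\xi_j=S-b$.
The upper bound in \eqref{eqn2.1} follows from $|b|\leq|H|<S$.
The lower bound follows from
\[
2S(S-b)=(S-b)^2+S^2-b^2\geq2\sigma_2[H]+|H|^2-|H\xi|^2.
\]
The polynomial
\[
\sigma_2[V+tH]=\sigma_2[V]+t\,\sigma_2^{ij}[H]V_{ij}+t^2\sigma_2[H]
\]
has positive leading coefficient and is nonpositive when $\tr(V+tH)=0$.
Its discriminant is therefore nonnegative, which is \eqref{eqn2.2}.
\end{proof}

If $f\geq\lambda$, then \eqref{eqn2.1} gives
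\begin{equation}\label{eqn2.3}
\frac{\lambda}{\Delta u}|\xi|^2\leq|\xi|_u^2\leq2\Delta u\,|\xi|^2.
\end{equation}
If in addition $L_uv=g$, then \eqref{eqn2.2} gives
\begin{equation}\label{eqn2.4}
\sigma_2\big[D^2v\big]\leq G,\quad G:=\frac{g^2}{4\lambda}.
\end{equation}

Given $v$, define the nonnegative definite matrix $T^{ij}:=|Dv|^2\delta_{ij}-v_iv_j$ and the operator
\begin{equation}\label{eqn2.5}
\mathcal Tw:=T^{ij}w_{ij}=\sigma_2^{ij}\big[D^2w\big]v_iv_j.
\end{equation}
Thus $\mathcal Tw$ is $|Dv|^2$ times the trace of $D^2w$ on the hyperplane orthogonal to $Dv$.
The second expression shows that $\mathcal Tu=|Dv|_u^2$ is the energy density of $v$ for $L_u$.

On $\partial\Omega$, let $\nu$ be the outward unit normal and $\mathrm{II}$ the second fundamental form, with $\tr\mathrm{II}=\mathcal H$.
Let $\nabla$ and $\Delta_{\partial}$ be the tangential gradient and the Laplace-Beltrami operator.
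The next lemma is a weighted form of Reilly's formula \cite{Reilly}.

\begin{lemma}\label{lem2.2}
Let $v,w\in C^2(\overline\Omega)$ and $\varphi:=v|_{\partial\Omega}$.
Then
\begin{equation}\label{eqn2.6}
\int_\Omega\left(\mathcal Tw+2w\,\sigma_2\big[D^2v\big]\right)
=\int_{\partial\Omega}\Big(w\big(\mathcal Hv_\nu^2+2v_\nu\Delta_\partial\varphi
+\mathrm{II}(\nabla\varphi,\nabla\varphi)\big)+w_\nu|\nabla\varphi|^2\Big).
\end{equation}
In particular, if $\sigma_2[D^2v]\leq G$, then
\begin{equation}\label{eqn2.7}
-\int\mathcal Tw\leq2\int Gw\quad\text{for all }0\leq w\in C_c^2(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
Both sides of \eqref{eqn2.6} are continuous in $v\in C^2(\overline\Omega)$, so we may assume that $v$ is smooth.
Put $Z^i:=\sigma_2^{ij}[D^2v]v_j=v_i\Delta v-v_{ij}v_j$.
Direct differentiation gives
\[
\partial_jT^{ij}=-Z^i,\quad \partial_iZ^i=2\sigma_2\big[D^2v\big].
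\]
After two integrations by parts, the left-hand side of \eqref{eqn2.6} equals
\[
\int_{\partial\Omega}\left(T^{ij}w_i\nu_j+w\,Z\cdot\nu\right).
\]
On the boundary, we have $\Delta v-D^2v(\nu,\nu)=\Delta_\partial\varphi+\mathcal Hv_\nu$ and $D^2v(\nu,\nabla\varphi)=\nabla v_\nu\cdot\nabla\varphi-\mathrm{II}(\nabla\varphi,\nabla\varphi)$.
Hence
\[
\begin{aligned}
T^{ij}w_i\nu_j&=w_\nu|\nabla\varphi|^2-v_\nu\nabla\varphi\cdot\nabla w,\\
Z\cdot\nu&=\mathcal Hv_\nu^2+v_\nu\Delta_\partial\varphi
-\nabla v_\nu\cdot\nabla\varphi+\mathrm{II}(\nabla\varphi,\nabla\varphi).
\end{aligned}
\]
Finally, integration by parts on $\partial\Omega$ gives
\[
-\int_{\partial\Omega}\nabla(wv_\nu)\cdot\nabla\varphi=\int_{\partial\Omega}wv_\nu\Delta_\partial\varphi,
\]
and \eqref{eqn2.6} follows.
\end{proof}

\subsection{Radial weights}

Fix $D>0$.
For $x_0\in\mathbb R^n$ and $0<s\leq D$, set
\begin{equation}\label{eqn2.8}
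w_s(x):=\frac12\int_{|x-x_0|^2}^{D^2}(s^2+t)^{(1-n)/2}\,dt.
\end{equation}
This function is smooth, and it is nonnegative on $\overline{B_D(x_0)}$.

\begin{lemma}\label{lem2.3}
For every $C^1$ function $v$, we have, in $\overline{B_D(x_0)}$,
\begin{equation}\label{eqn2.9}
-\mathcal Tw_s\geq cs^{1-n}|Dv|^2\mathbf 1_{B_s(x_0)},\quad
w_s+|Dw_s|\leq C|x-x_0|^{2-n}.
\end{equation}
Moreover, for $p$ and $\alpha$ as in \eqref{eqn1.3} and every $G\geq0$,
\begin{equation}\label{eqn2.10}
\int_{B_D(x_0)}Gw_s\leq Cs^{2\alpha-1}\|G\|_{L^{p/2}(B_D(x_0))}.
\end{equation}
The constants depend only on $n$, $p$, and $D$.
\end{lemma}

\begin{proof}
Put $y:=x-x_0$ and $m:=(s^2+|y|^2)^{(1-n)/2}$.
Then
\[
Dw_s=-my,\quad D^2w_s=-mI+(n-1)m\frac{y\otimes y}{s^2+|y|^2}.
\]
Since $\tr T=(n-1)|Dv|^2$ and $T^{ij}y_iy_j=|y|^2|Dv|^2-(y\cdot Dv)^2$, we obtain
\[
-\mathcal Tw_s=(n-1)m\,\frac{s^2|Dv|^2+(y\cdot Dv)^2}{s^2+|y|^2}.
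\]
This proves the first inequality in \eqref{eqn2.9}.
The second follows from $|Dw_s|\leq|y|^{2-n}$ and
\[
w_s\leq\begin{cases}
D,&n=2,\\
\log(D/|y|),&n=3,\\
C(s+|y|)^{3-n},&n\geq4.
\end{cases}
\]

Let $p'$ be the exponent conjugate to $p/2$.
If $p>2n/3$, then $(n-3)p'<n$, so $\|w_s\|_{L^{p'}}\leq C$.
If $p<2n/3$, then $n\geq4$ and $(n-3)p'>n$, so
\[
\|w_s\|_{L^{p'}}\leq Cs^{3-n+n/p'}=Cs^{3-2n/p}.
\]
In both cases $\|w_s\|_{L^{p'}}\leq Cs^{2\alpha-1}$, and H\"older's inequality gives \eqref{eqn2.10}.
\end{proof}

We use Morrey's Dirichlet growth theorem in the following form; see \cite{Giusti}.
If $U$ is a bounded Lipschitz domain and
\[
\int_{U\cap B_s(x_0)}|Dv|^2\leq K^2s^{n-2+2\alpha}\quad(x_0\in U,\ 0<s\leq s_0),
\]
then $[v]_{C^\alpha(U)}\leq CK$, where $C$ depends only on $n$, $\alpha$, $s_0$, and $U$.

\begin{proof}[Proof of Theorem~\ref{thm1.3}]
By linearity, we may assume $\|\varphi\|_{C^2(\partial\Omega)}+\|g\|_{L^p(\Omega)}\leq1$.
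Take $D:=\operatorname{diam}\Omega$ and $x_0\in\Omega$ in \eqref{eqn2.8}.
Strict mean convexity gives
\[
\mathcal Hv_\nu^2+2v_\nu\Delta_\partial\varphi\geq-\frac{(\Delta_\partial\varphi)^2}{\mathcal H}\geq-C.
\]
Using \eqref{eqn2.6} with $w=w_s$, together with \eqref{eqn2.4} and Lemma~\ref{lem2.3}, we find
\[
cs^{1-n}\int_{\Omega\cap B_s(x_0)}|Dv|^2
\leq2\int_\Omega Gw_s+C\int_{\partial\Omega}|x-x_0|^{2-n}\,dS
\leq Cs^{2\alpha-1}.
\]
Here the boundary integral is bounded uniformly in $x_0$, because $\partial\Omega$ has dimension $n-1$, and $s^{2\alpha-1}\geq c$ because $\alpha\leq1/2$.
The choice $s=D$ bounds $\|Dv\|_{L^2(\Omega)}$, and Morrey's theorem bounds $[v]_{C^\alpha(\Omega)}$.
The boundary values then bound $\|v\|_{L^\infty(\Omega)}$.
\end{proof}

\section{From \texorpdfstring{$C^{1,\gamma}$}{C1,gamma} potentials to \texorpdfstring{$C^{1/2}$}{C1/2} estimates}\label{sec3}

We first localize the preceding argument.
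The result is a first order counterpart of \cite[Theorem~1.1]{Lyu}, and it does not involve $u$.

\begin{proposition}\label{prop3.1}
Let $v\in C^2(B_1)$ satisfy $\sigma_2[D^2v]\leq G$ with $G\geq0$.
Then
\[
[v]_{C^\alpha(B_{1/2})}^2\leq C\left(\|Dv\|_{L^2(B_1)}^2+\|G\|_{L^{p/2}(B_1)}\right),
\]
where $C$ depends only on $n$ and $p$.
\end{proposition}

\begin{proof}
Let $x_0\in B_{1/2}$ and $0<s\leq1/8$, and take $D:=1/2$ in \eqref{eqn2.8}.
Choose a cutoff $\eta\in C_c^\infty(B_{1/4}(x_0))$ with $0\leq\eta\leq1$, $\eta=1$ on $B_{1/8}(x_0)$, and $\|\eta\|_{C^2}\leq C$.
By \eqref{eqn2.9}, $w_s$ and $Dw_s$ are bounded on the support of $D\eta$, independently of $s$.
Therefore
\[
-\mathcal T(\eta w_s)\geq cs^{1-n}|Dv|^2\mathbf 1_{B_s(x_0)}-C|Dv|^2.
\]
Now \eqref{eqn2.7} and \eqref{eqn2.10} give
\[
\int_{B_s(x_0)}|Dv|^2\leq Cs^{n-1}\|Dv\|_{L^2(B_1)}^2+Cs^{n-2+2\alpha}\|G\|_{L^{p/2}(B_1)},
\]
and Morrey's theorem applies.
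\end{proof}

The $W^{1,2}$ norm here cannot be replaced by the $L^\infty$ norm, since every function of one variable satisfies $\sigma_2[D^2v]=0$.
To bound it we must use the potential.
We also need a standard iteration lemma \cite[Lemma~6.1]{Giusti}.

\begin{lemma}\label{lem3.2}
Let $\Phi\geq0$ be bounded on $[r_0,r_1]$.
Suppose that, for some $B,\beta>0$,
\[
\Phi(r)\leq\frac34\Phi(R)+B(R-r)^{-\beta}\quad(r_0\leq r<R\leq r_1).
\]
Then $\Phi(r_0)\leq C_\beta B(r_1-r_0)^{-\beta}$.
\end{lemma}

\begin{proof}
Choose $\tau\in(0,1)$ with $\tau^\beta>3/4$, iterate the hypothesis along the radii $r_1-\tau^j(r_1-r_0)$, and sum the geometric series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1.1}]
We may assume $\|v\|_{L^\infty(B_2)}+\|g\|_{L^p(B_2)}\leq1$.
The function $G$ in \eqref{eqn2.4} then satisfies $\|G\|_{L^1(B_2)}+\|G\|_{L^{p/2}(B_2)}\leq C$.

\smallskip\noindent
\emph{Step 1. The energy bound.}
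The divergence theorem and $|Du|\leq A$ give
\begin{equation}\label{eqn3.1}
\mu(B_{7/4})=\int_{\partial B_{7/4}}u_\nu\,dS\leq C.
\end{equation}
Let $\eta\in C_c^\infty(B_{7/4})$ be a fixed cutoff equal to one on $B_{3/2}$.
We test the divergence form of \eqref{eqn1.1} with $\eta^2v$ and use \eqref{eqn2.3} and \eqref{eqn3.1} to obtain
\begin{equation}\label{eqn3.2}
\int_{B_{3/2}}|Dv|_u^2\leq4\int v^2|D\eta|_u^2+2\int\eta^2|vg|\leq C.
\end{equation}

\smallskip\noindent
\emph{Step 2. Averaging and ellipticity.}
Fix a nonnegative radial function $\zeta\in C_c^\infty(B_1)$ with integral one.
For $0<h<1/2$, put
\[
\zeta_h(x):=h^{-n}\zeta(x/h),\quad u_h:=u*\zeta_h,\quad a:=Ah^{1+\gamma}.
\]
The function $u$ is subharmonic, and the convolution preserves affine functions.
Also,
\[
\Delta u_h(x)=\int\big(Du(x-y)-Du(x)\big)\cdot D\zeta_h(y)\,dy.
\]
Hence, in $B_{3/2}$,
\[
0\leq u_h-u\leq a,\quad \Delta u_h\leq Ch^{\gamma-1}.
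\]
By the convexity of $\Gamma_2$ and the concavity of $\sigma_2^{1/2}$, the function $u_h$ is $2$-admissible with $\sigma_2[D^2u_h]\geq\lambda$.
Applying \eqref{eqn2.3} to $u_h$ and using \eqref{eqn2.5}, we get
\[
\mathcal Tu_h=|Dv|_{u_h}^2\geq ch^{1-\gamma}|Dv|^2.
\]
Thus $z:=(u_h-u)/a$ satisfies $0\leq z\leq1$.
Since $1\leq e^z\leq e$ and both $\mathcal Tu_h$ and $\mathcal Tu$ are nonnegative,
\begin{equation}\label{eqn3.3}
e^z\,\mathcal Tz\geq\frac{\mathcal Tu_h-e\,\mathcal Tu}{a}
\geq ch^{-2\gamma}|Dv|^2-Ch^{-1-\gamma}|Dv|_u^2\quad\text{in }B_{3/2}.
\end{equation}

\smallskip\noindent
\emph{Step 3. The transverse inequality.}
Let $1\leq r<R\leq3/2$ and $d:=R-r$.
Choose $\eta\in C_c^\infty(B_R)$ with $0\leq\eta\leq1$, $\eta=1$ on $B_r$, and $|D\eta|^2+|D^2\eta|\leq Cd^{-2}$.
We apply \eqref{eqn2.7} to
\[
w:=\eta^2\left(e-e^z\right)\geq0.
\]
Differentiation gives
\[
-\mathcal Tw=\eta^2e^z\,\mathcal Tz
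+e^z\left(\eta^2T^{ij}z_iz_j+4\eta\,T^{ij}\eta_iz_j\right)-(e-e^z)\,\mathcal T(\eta^2).
\]
Because $T$ is nonnegative definite,
\[
\eta^2T^{ij}z_iz_j+4\eta\,T^{ij}\eta_iz_j\geq-4T^{ij}\eta_i\eta_j.
\]
Since $|T|\leq C|Dv|^2$, it follows that
\[
-\mathcal Tw\geq\eta^2e^z\,\mathcal Tz-Cd^{-2}|Dv|^2\mathbf 1_{B_R}.
\]
We integrate this inequality and use \eqref{eqn2.7}, \eqref{eqn3.3}, and \eqref{eqn3.2}.
The result is
\[
ch^{-2\gamma}\int_{B_r}|Dv|^2\leq Cd^{-2}\int_{B_R}|Dv|^2+Ch^{-1-\gamma}+2e\int_{B_R}G.
\]
Therefore, with $C_1$ independent of $h$, $r$, and $R$,
\begin{equation}\label{eqn3.4}
\int_{B_r}|Dv|^2\leq C_1\left(\frac{h^{\gamma}}{d}\right)^2\int_{B_R}|Dv|^2+C_1h^{\gamma-1}.
\end{equation}

\smallskip\noindent
\emph{Step 4. The integral estimate.}
Take $h:=(c_0d)^{1/\gamma}$, where $c_0\in(0,1)$ is fixed so that $C_1c_0^2\leq3/4$.
Then $h<1/2$, and \eqref{eqn3.4} becomes
\[
\int_{B_r}|Dv|^2\leq\frac34\int_{B_R}|Dv|^2+C(R-r)^{-(1-\gamma)/\gamma}.
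\]
The integrals are finite because $v\in C^1(\overline{B_{3/2}})$.
Lemma~\ref{lem3.2} gives $\int_{B_1}|Dv|^2\leq C$.
Together with \eqref{eqn2.4} and Proposition~\ref{prop3.1}, this proves \eqref{eqn1.4}.
\end{proof}

\section{The Harnack inequality}\label{sec4}

Set $\chi:=n/(n-1)$.
If $f\geq\lambda$, Theorem~\ref{thmA.1} gives, for every nonnegative Lipschitz function $\phi$ with compact support,
\begin{equation}\label{eqn4.1}
\|\phi\|_{L^\chi(\mu)}\leq C\int(\Delta u)^{1/2}|D\phi|_u\,dx.
\end{equation}
By \eqref{eqn2.3}, the same measure $\mu$ controls the energy of Euclidean cutoff functions.
Moser's iteration can therefore be carried out on Euclidean balls.

\begin{proof}[Proof of Theorem~\ref{thm1.2}]
\emph{Step 1. Reduction to $g=0$.}
On $\overline{B_{7/4}}$, the operator $L_u$ is strictly elliptic with $C^2$ coefficients, and $g\in C^1$.
Schauder theory gives $v_0\in C^2(\overline{B_{7/4}})$ with $L_uv_0=g$ in $B_{7/4}$ and $v_0=0$ on $\partial B_{7/4}$.
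By Theorem~\ref{thm1.3}, $\|v_0\|_{L^\infty}\leq C\|g\|_{L^p(B_2)}$.
For each $\epsilon>0$, the function $v-v_0+\|v_0\|_{L^\infty}+\epsilon$ is a positive solution of the homogeneous equation.
It thus suffices to prove $\sup_{B_{1/2}}v\leq C\inf_{B_{1/2}}v$ when $v\in C^2(B_{7/4})$ is positive and $L_uv=0$.

For such $v$, any real $q\neq1$, and any $\eta\in C_c^\infty(B_{7/4})$, testing with $\eta^2v^{q-1}$ gives
\begin{equation}\label{eqn4.2}
\int\eta^2v^{q-2}|Dv|_u^2\leq\frac4{(q-1)^2}\int v^q|D\eta|_u^2
\leq\frac8{(q-1)^2}\int v^q|D\eta|^2\,d\mu.
\end{equation}
The mass bound \eqref{eqn3.1} also holds, since it uses only $|Du|\leq A$.

\smallskip\noindent
\emph{Step 2. The logarithmic estimate.}
Taking $q=0$ in \eqref{eqn4.2} gives $\int_{B_{3/2}}|D\log v|_u^2\leq C$.
By \eqref{eqn2.3} and the Cauchy-Schwarz inequality,
\[
\int_{B_{3/2}}|D\log v|\leq\lambda^{-1/2}\mu(B_{3/2})^{1/2}
\left(\int_{B_{3/2}}|D\log v|_u^2\right)^{1/2}\leq C.
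\]
Multiply $v$ by a constant so that $\int_{B_{3/2}}\log v\,dx=0$.
The Poincar\'e inequality then gives $\|\log v\|_{W^{1,1}(B_{3/2})}\leq C$.
With a fixed nonnegative cutoff $\eta\in C_c^\infty(B_{3/2})$ equal to one on $B_1$, we conclude that
\begin{equation}\label{eqn4.3}
\int_{B_1}|\log v|\,d\mu\leq\int\eta|\log v|\,\Delta u
=-\int Du\cdot D\big(\eta|\log v|\big)\leq C.
\end{equation}

\smallskip\noindent
\emph{Step 3. Moser's iteration.}
Let $\mathcal Q:=\{\pm\chi^{j+1/2}:j\in\mathbb Z\}$.
This set is invariant under multiplication by $\chi$, and $|q/(q-1)|\leq C$ on it.
Take $q\in\mathcal Q$ and $1/2\leq r<R\leq1$.
Let $\eta\in C_c^\infty(B_R)$ satisfy $0\leq\eta\leq1$, $\eta=1$ on $B_r$, and $|D\eta|\leq2/(R-r)$.
Applying \eqref{eqn4.1} to $\phi=\eta^2v^q$ and then using \eqref{eqn4.2}, we obtain
\[
\begin{aligned}
\left(\int_{B_r}v^{q\chi}\,d\mu\right)^{1/\chi}
&\leq C\left(\int\eta^2v^q\,d\mu\right)^{1/2}\left(\int\big|D(\eta v^{q/2})\big|_u^2\right)^{1/2}\\
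&\leq\frac C{R-r}\int_{B_R}v^q\,d\mu.
\end{aligned}
\]
Iterate with the exponents $q\chi^j$ and the radii $r+2^{-j}(R-r)$.
Since $\sum_{j\geq0}\chi^{-j}=n$ and $\mu$ has a positive continuous density,
\begin{equation}\label{eqn4.4}
\sup_{B_r}v^q\leq\frac C{(R-r)^n}\int_{B_R}v^q\,d\mu,
\end{equation}
with $C$ independent of $q\in\mathcal Q$.

\smallskip\noindent
\emph{Step 4. The bound for $\log v$.}
This step is the argument of Bombieri-Giusti \cite{BG}.
Fix a sign, and put $\ell:=\pm\log v$ and $\Phi(r):=\sup_{B_r}\ell_+$.
Let $1/2\leq r<R\leq1$, and suppose first that $\Psi:=\Phi(R)\geq e$.
Choose $q\in\mathcal Q$ of the fixed sign such that
\[
\frac{\log\Psi}{\chi\Psi}\leq|q|\leq\frac{\log\Psi}{\Psi}.
\]
Then $v^q=e^{|q|\ell}$ and $e^{|q|\Psi}\leq\Psi$.
By \eqref{eqn4.3}, $\mu(\{\ell>\Psi/2\}\cap B_R)\leq C/\Psi$.
Hence
\[
\int_{B_R}v^q\,d\mu\leq Ce^{|q|\Psi/2}+\frac C\Psi e^{|q|\Psi}\leq Ce^{|q|\Psi/2}.
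\]
Taking logarithms in \eqref{eqn4.4} gives, for some $C_2\geq1$,
\[
\Phi(r)\leq\frac\Psi2+\frac{\chi\Psi}{\log\Psi}\log\frac{C_2}{(R-r)^n}.
\]
If $\Psi\geq\big(C_2(R-r)^{-n}\big)^{4\chi}$, the right-hand side is at most $3\Psi/4$.
Otherwise, and also when $\Psi<e$, we have $\Phi(r)\leq\Psi\leq C(R-r)^{-8n}$, because $\chi\leq2$.
In all cases,
\[
\Phi(r)\leq\frac34\Phi(R)+C(R-r)^{-8n}.
\]
Lemma~\ref{lem3.2} gives $\Phi(1/2)\leq C$ for both signs.
Thus $|\log v|\leq C$ in $B_{1/2}$, which proves the theorem.
\end{proof}

By the rescaling $u\mapsto r^{-2}u(x_0+r\,\cdot)$, which preserves the density bounds, and by a finite covering, Theorems~\ref{thm1.1} and~\ref{thm1.2} hold for any pair of concentric balls.

\begin{proof}[Proof of Corollary~\ref{cor1.4}]
Lyu's estimate \cite[Corollary~1.4]{Lyu} states that a bounded $2$-admissible function $u\in C^4(B_2)$ with \eqref{eqn1.7} satisfies $\|u\|_{C^{1,\gamma}(B_{1/2})}\leq C$.
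Here $\gamma\in(0,1)$ depends only on $n,\lambda,\Lambda$, and $C$ depends in addition on $\|u\|_{L^\infty(B_2)}$.
Rescaling and covering give
\begin{equation}\label{eqn4.5}
\|u\|_{C^{1,\gamma}(B_{3/2})}\leq C.
\end{equation}
Now apply Theorems~\ref{thm1.1} and~\ref{thm1.2} to the pair $B_{1/2}\subset B_{3/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1.5}]
Put $u:=(u_1+u_2)/2$.
By concavity, $u$ is $2$-admissible with density at least $\lambda$.
It satisfies \eqref{eqn4.5} because $u_1$ and $u_2$ do.
Since $\sigma_2$ is a quadratic form, $L_u(u_1-u_2)=f_1-f_2$.
Theorems~\ref{thm1.1} and~\ref{thm1.2} give the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1.6}]
By \eqref{eqn1.7}, the solution $v:=f^{\theta-1}$ of $L_uv=0$ lies between two positive constants.
Corollary~\ref{cor1.4} and a covering give $\|v\|_{C^{1/2}(B_{3/2})}\leq C$, and hence $\|f\|_{C^{1/2}(B_{3/2})}\leq C$.
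The interior estimate of Chen-Zhou-Zhu \cite{CZZ} bounds $\|u\|_{C^{2,1/2}(B_1)}$ in terms of $n$, $\lambda$, $\|f\|_{C^{1/2}(B_{3/2})}$, and $\|u\|_{L^\infty(B_{3/2})}$.
Thus $L_u$ is uniformly elliptic in $B_1$, with controlled $C^{1/2}$ coefficients.
Schauder estimates, applied alternately to $L_uv=0$ and to $L_u(\partial_ku)=\partial_kf$, bound all derivatives of $u$ in $B_{1/2}$.

For an entire solution, the functions $R^{-2}u(R\,\cdot)$ with $R\geq1$ satisfy \eqref{eqn1.7} and \eqref{eqn1.8} and are uniformly bounded in $B_2$.
Hence $|D^3u|\leq C/R$ in $B_{R/2}$, and letting $R\to\infty$ gives $D^3u=0$.
\end{proof}

\appendix

\section{A Sobolev inequality for the linearized operator}

Sobolev inequalities for the linearized Monge-Amp\`ere operator were proved by Tian-Wang \cite{TianWang}.
The inequality below is taken with respect to $\Delta u\,dx$ and holds on the whole $2$-admissible branch.
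Its proof uses the change of variables of the partial Legendre transform.
Since $u$ need not be convex, this map need not be injective, and we count preimages with sign.

\begin{theorem}\label{thmA.1}
Let $U\subset\mathbb R^n$ be open, and let $u\in C^3(U)$ be $2$-admissible with $f\geq\lambda$.
Then every nonnegative Lipschitz function $\phi$ with compact support in $U$ satisfies
\[
\left(\int\phi^{n/(n-1)}\,d\mu\right)^{(n-1)/n}\leq CJ(\phi),\quad
J(\phi):=\int(\Delta u)^{1/2}|D\phi|_u\,dx,
\]
where $C$ depends only on $n$ and $\lambda$.
\end{theorem}

\begin{proof}
Indices are not summed in this proof.

\smallskip\noindent
\emph{Step 1. Pointwise bounds.}
Lagrange's identity gives
\[
|D^2u|^2|D\phi|^2-|D^2u\,D\phi|^2=\sum_k\sum_{i<j}(u_{ki}\phi_j-u_{kj}\phi_i)^2.
\]
By \eqref{eqn2.1}, it follows that for all $j,k$,
\begin{equation}\label{eqnA.1}
|\phi_k|+|u_{kk}\phi_j-u_{kj}\phi_k|\leq C(\Delta u)^{1/2}|D\phi|_u\quad\text{a.e.}
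\end{equation}

\smallskip\noindent
\emph{Step 2. The signed push-forward.}
Fix $k$, and let $Y(x)$ be the point obtained from $x$ by replacing $x_k$ with $\partial_ku(x)$.
Then $\det DY=u_{kk}$.
By the area formula, the function
\[
\overline\phi(y):=\sum_{x\in Y^{-1}(y)}\phi(x)\operatorname{sgn}u_{kk}(x)
\]
belongs to $L^1(\mathbb R^n)$ and has compact support, and
\begin{equation}\label{eqnA.2}
\int\overline\phi\,\psi\,dy=\int\phi\,\psi(Y)\,u_{kk}\,dx
\end{equation}
for every bounded Borel function $\psi$.

Let $\psi\in C_c^\infty(\mathbb R^n)$ and $\Psi:=\psi\circ Y$.
The chain rule gives
\[
\psi_k(Y)u_{kk}=\Psi_k,\quad
\psi_j(Y)u_{kk}=u_{kk}\Psi_j-u_{kj}\Psi_k\quad(j\neq k).
\]
We insert these identities in \eqref{eqnA.2} and integrate by parts.
The third derivatives of $u$ cancel, and we obtain
\[
\int\overline\phi\,\psi_k\,dy=-\int\Psi\phi_k\,dx,\quad
\int\overline\phi\,\psi_j\,dy=-\int\Psi\,(u_{kk}\phi_j-u_{kj}\phi_k)\,dx\quad(j\neq k).
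\]
By \eqref{eqnA.1}, $\overline\phi\in BV(\mathbb R^n)$, with total variation at most $CJ(\phi)$.
The Euclidean Sobolev inequality gives $\|\overline\phi\|_{L^{n/(n-1)}}\leq CJ(\phi)$.

The function $\overline\phi$ vanishes outside $Y(\{\phi>0\})$.
Since $|u_{kk}|\leq|D^2u|\leq\Delta u$, this set has Lebesgue measure at most $\mu(\{\phi>0\})$.
Taking $\psi=1$ in \eqref{eqnA.2} and using H\"older's inequality, we get
\[
\int\phi\,u_{kk}\,dx=\int\overline\phi\,dy\leq C\mu(\{\phi>0\})^{1/n}J(\phi).
\]
Summation over $k$ gives
\begin{equation}\label{eqnA.3}
\int\phi\,d\mu\leq C\mu(\{\phi>0\})^{1/n}J(\phi).
\end{equation}

\smallskip\noindent
\emph{Step 3. Truncation.}
For $t>0$, put $m(t):=\mu(\{\phi>t\})$ and $I(t):=J((\phi-t)_+)$.
Both functions are nonincreasing, and $m$ is right continuous.
Applying \eqref{eqnA.3} to $\min\{(\phi-t)_+,\epsilon\}$ yields
\[
\epsilon\,m(t+\epsilon)\leq Cm(t)^{1/n}\big(I(t)-I(t+\epsilon)\big).
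\]
Letting $\epsilon\downarrow0$, we find $m(t)^{(n-1)/n}\leq-CI'(t)$ for almost every $t$.
Since $\phi=\int_0^\infty\mathbf 1_{\{\phi>t\}}\,dt$, Minkowski's inequality gives
\[
\|\phi\|_{L^{n/(n-1)}(\mu)}\leq\int_0^\infty m(t)^{(n-1)/n}\,dt\leq CJ(\phi).\qedhere
\]
\end{proof}

\end{document}
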